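\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\def\cb{\mathbb{C}}
\def\pb{\mathbb{P}}
\def\ab{\mathbb{A}}
\def\oc{\mathcal{O}}
\def\af{\mathbf{a}}
\def\ff{\mathbf{F}}

\title{\textbf{A Short Proof of Effective Bounds\\ in the Kobayashi and Debarre Conjectures}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give short proofs of Deng's effective versions of the Kobayashi and Debarre conjectures. We first observe that hyperbolicity follows from the ampleness of a twisted Pl\"ucker line bundle. We then check this ampleness for one equation of Fermat type, by a count of linear conditions and the rational root test. It follows that, for any very ample line bundle $L$ on a projective manifold of dimension $n$, a general member of $|L^d|$ is Kobayashi hyperbolic when $d\geq 23n^9$. The same setting, together with B\'ezout's inequality, gives the ampleness of the cotangent bundle of general complete intersections.
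\end{abstract}

\section{Introduction}\label{intro}

Kobayashi conjectured that a general hypersurface of high degree in $\pb^n$ is hyperbolic. Two methods have established this. Siu's method of slanted vector fields \cite{Siu15} is designed for $\pb^n$. Brotbek's method of Wronskians \cite{Bro17} applies to any projective manifold $X$ with a very ample line bundle $L$. Deng \cite{Den16} made the second method effective: he proved that a general member of $|L^d|$ is hyperbolic when
\begin{equation}\label{deng}
d\geq n^{n+1}(n+1)^{n+2}(n^3+2n^2+2n-1)+n^3+3n^2+3n,\qquad n=\dim X.
\end{equation}
The simplest earlier proof that we know in this generality is Demailly's \cite[\S12]{Dem20}, which also gives an exponential bound. These three Wronskian proofs take place on the blow-up of the Demailly--Semple tower along the Wronskian ideal sheaf. They require a study of this sheaf in families, and the control of a base locus of jet differentials.

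We keep Brotbek's plan, which consists of two problems.

\begin{problem}\label{pb1}
Find a Zariski open condition on $F\in H^0(X,L^d)$ which forces $\{F=0\}$ to be hyperbolic.
\end{problem}

\begin{problem}\label{pb2}
Find one section $F$ which satisfies this condition.
\end{problem}

For Problem \ref{pb1} we take the closure of the jets of curves in a Grassmannian, and we ask that a twist of the Pl\"ucker bundle be ample on the locus cut out by $F$. The tower, the ideal sheaf and the blow-up are not needed.

The main new step concerns Problem \ref{pb2}. We take for $F$ a sum of blocks, each built from high powers of just \emph{two} sections $\tau_i,\tau_j$ of $L$. When the jet order is large, a determinant eliminates all the blocks but one. On any algebraic curve this leaves a polynomial equation in the single unknown $(\tau_j/\tau_i)^r$. The denominator of a root divides the leading coefficient, and this is exactly the positivity we need. No base locus has to be determined, and the resulting bound is polynomial.

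\begin{main}\label{main}
Let $X$ be a complex projective manifold of dimension $n\geq2$, and let $L$ be very ample on $X$. If $d\geq 23n^9$, then a general hypersurface in $|L^d|$ is Kobayashi hyperbolic.
\end{main}

Throughout, ``general'' means ``in a non-empty Zariski open set''. Main Theorem \ref{main} contains Deng's theorem. Indeed, for $n=2$ the bound \eqref{deng} is $12338>23\cdot2^9$, and for $n\geq3$ it exceeds $n^{12}\geq 27n^9$. For $n=1$ there is nothing to prove.

The second main result of \cite{Den16} is an effective form of Debarre's conjecture, which was proved by Xie \cite{Xie18} and by Brotbek and Darondeau \cite{BD18}. We recover it as well.

\begin{main}\label{debarre}
Let $X$, $L$, $n$ be as above, let $c=\lceil n/2\rceil$, and let $d>4n^{n+2}+2n$. Then the intersection of $c$ general hypersurfaces in $|L^d|$ has ample cotangent bundle. So does its intersection with further general hypersurfaces of arbitrary degrees.
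\end{main}

Deng's bound is $4c(2n-1)^{2c+1}+6n-3$. It is larger than ours, since $2c\geq n$ and $(2-1/n)^{n+1}>2$.

Several ingredients are borrowed. Equations of Fermat type with variable coefficients, and the divisibility in Lemma \ref{division}, come from \cite{Bro17,BD18,Xie18}. The idea that a large jet order makes the terms of the equation almost independent is Demailly's \cite[\S12]{Dem20}. His proof is the closest to ours; it uses monomials with many common factors where we use binary blocks. Our jet space is a model of the curvilinear Hilbert scheme studied by B\'erczi \cite{Ber17}; see also \cite[\S2]{BK24}. The proof of Theorem \ref{criterion} adapts the known proof of the vanishing theorem for jet differentials along Brody curves, found in Demailly's expositions. In a different setting, a pencil is also used to bound the degree of a moving linear space from below in \cite[\S2.1]{GHX26}.

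Besides elementary algebraic geometry and function theory, we use only the following classical facts.
\begin{itemize}
\item[(A)] A compact complex manifold which is not Kobayashi hyperbolic receives a non-constant holomorphic map from $\cb$ with bounded derivative \cite{Bro78}.
\item[(B)] On a projective scheme, the tensor product of a nef and an ample line bundle is ample, and intersection numbers of nef classes with subvarieties are non-negative \cite[\S1.4]{Laz04}.
\item[(C)] Given a projective morphism $\mathcal Z\to T$, not necessarily flat, and a line bundle on $\mathcal Z$, the set of $t\in T$ such that the bundle is ample on the fiber over $t$ (equivalently, on the reduced fiber) is Zariski open \cite[Theorem 1.2.17]{Laz04}.
\end{itemize}

\section{The Wronskian Line Bundle on a Grassmannian}\label{wronskian}

Fix integers $d\geq k\geq1$ and set $V:=H^0(X,L^d)$. Let $J^kL^d$ be the vector bundle of $k$-jets of sections of $L^d$, and let $j^ks$ be its section defined by $s\in V$. Recall that the global sections of $L^a$ generate $k$-jets at every point when $a\geq k$, because quotients of sections of $L$ provide local coordinates.

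To a germ $f:(\cb,0)\to X$ with $f'(0)\neq0$ we attach the subspace
$$
K_f:=\{s\in V\mid s\circ f \text{ vanishes to order}>k\text{ at }0\},
$$
which has codimension $k+1$. Let $G$ be the Grassmannian of subspaces of $V$ of this codimension, and let $Z\subset X\times G$ be the Zariski closure of the set of all pairs $(f(0),K_f)$, with its reduced structure. Such a pair depends algebraically on the $k$-jet of $f$, so
\begin{equation}\label{dim}
\dim Z\leq n(k+1).
\end{equation}
We omit pull-backs from the notation. Let $E$ be the bundle of rank $k+1$ on $Z$ with fiber $V/K$ at $(x,K)$. Each $s\in V$ defines a section $[s]$ of $E$. For $\ff=(F_1,\ldots,F_c)\in V^c$ we set
$$
Z_\ff:=\{z\in Z\mid [F_1](z)=\cdots=[F_c](z)=0\},\qquad
\Lambda:=\det E\otimes L^{-d(k+1)}.
$$

\begin{thm}\label{criterion}
Let $F\in V$ define a smooth hypersurface $H$. If $\Lambda$ is ample on $Z_F$, then $H$ is Kobayashi hyperbolic.
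\end{thm}

\begin{proof}
Otherwise (A) gives a non-constant $f:\cb\to H$ with bounded derivative. On $U:=\{f'\neq0\}$ it lifts to the holomorphic map $g:U\to Z_F$ given by $g(t):=(f(t),K_{f(t+\cdot)})$. In a local trivialization of $L$, consider the Wronskian
$$
W(t)(s_0,\ldots,s_k):=\det\big((s_j\circ f)^{(i)}(t)\big)_{0\leq i,j\leq k},\qquad s_j\in V.
$$
Multiplying all the $s_j\circ f$ by a function multiplies this determinant by the $(k+1)$-th power of that function. So $W(t)$ is a well-defined element of $\bigwedge^{k+1}V^*\otimes L^{d(k+1)}_{f(t)}$. For $t\in U$ it is the wedge product of $k+1$ independent linear forms which define $K_{f(t+\cdot)}$. It is therefore a non-zero vector of the line $\Lambda^{-1}_{g(t)}$.

Moreover $W$ is bounded. Indeed, cover $X$ by finitely many open sets such that $L$ is trivial near the closure of each. Since $f$ is Lipschitz, it maps every disc of some fixed radius into one of these sets. Cauchy's inequalities then bound the entries of the determinant uniformly in $t$.

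Let $\Lambda^p$ be very ample on $Z_F$, and let $\sigma\in H^0(Z_F,\Lambda^p)$. As $Z_F$ is compact, the holomorphic function $\langle\sigma(g(t)),W(t)^{\otimes p}\rangle$ is bounded on $U$. It extends across the discrete set $\cb\setminus U$, and so it is constant by Liouville's theorem. As $\sigma$ runs through a basis, these functions are homogeneous coordinates of $g(t)$. Hence $g$ is constant, and so is $f$, a contradiction.
\end{proof}

\section{An Effective Criterion for Ampleness}\label{effective}

From now on we write
\begin{equation}\label{decomp}
d=\epsilon+\delta(r+k),\qquad \epsilon\geq k,\quad \delta,r\geq1,\tag{$\bigstar$}
\end{equation}
and we set
$$
q:=d-\delta r=\epsilon+k\delta,\qquad E':=E\otimes L^{-\delta r},\qquad\text{so that}\quad \det E'=\Lambda\otimes L^{(k+1)q}.
$$

\begin{lem}\label{division}
For every non-zero $m\in H^0(X,L^\delta)$ there is a linear map $\theta_m:H^0(X,L^\epsilon)\to H^0(Z,E')$ such that
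$$
[a\,m^{r+k}]=m^r\,\theta_m(a).
$$
At any point $z\in Z$ where $m\neq0$, the map $a\mapsto\theta_m(a)(z)$ is onto $E'_z$.
\end{lem}

\begin{proof}
The kernel of $j^k:V\otimes\oc_Z\to J^kL^d$ is a subbundle. It maps to zero in $E$ at the points $(f(0),K_f)$, which are dense, and hence everywhere. So there is a surjection $J^kL^d\to E$ on $Z$ which sends $j^ks$ to $[s]$.

By Leibniz's rule, $m^r$ divides all derivatives of $am^{r+k}$ of order at most $k$. Thus $m^{-r}j^k(am^{r+k})$ is a regular section of $J^kL^d\otimes L^{-\delta r}$. We let $\theta_m(a)$ be its image in $E'$. The last assertion holds because $L^\epsilon$ generates $k$-jets, and multiplication by a unit is bijective on $k$-jets.
\end{proof}

A \emph{curve in $Z_\ff$} will be a morphism to $Z_\ff$ from a smooth connected projective curve $C$. We write $\deg_C$ for the degree of the pull-back of a bundle to $C$.

\begin{thm}\label{openness}
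Let $\beta$ be a positive integer such that
\begin{equation}\label{large}
r>\beta(k+1)q,\qquad\text{or equivalently}\qquad d>q\big(1+\beta\delta(k+1)\big).\tag{$\blacklozenge$}
\end{equation}
Suppose that there is one $\ff\in V^c$ such that every curve $C$ in $Z_\ff$ with $\deg_CL>0$ satisfies
\begin{equation}\label{curves}
r\deg_CL\leq\beta\deg_CE'.\tag{$\spadesuit$}
\end{equation}
Then $\Lambda$ is ample on $Z_{\ff'}$ for general $\ff'\in V^c$.
\end{thm}

\begin{proof}
Let $C$ be a curve in $Z_\ff$. If $\deg_CL>0$, then
$$
\beta\deg_C\Lambda\geq\big(r-\beta(k+1)q\big)\deg_CL\geq\deg_CL.
$$
If $\deg_CL=0$, then $\deg_C\Lambda=\deg_CE\geq0$. So $\Lambda^\beta\otimes L^{-1}$ is nef on $Z_\ff$. For $b:=d(k+1)+1$, the bundle $\Lambda\otimes L^b=\det E\otimes L$ is the restriction of an ample bundle on $X\times G$. By (B),
$$
\Lambda^{\beta b+1}=(\Lambda^\beta\otimes L^{-1})^b\otimes(\Lambda\otimes L^b)
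$$
is ample on $Z_\ff$. Now apply (C) to the projection $\{(z,\ff')\in Z\times V^c\mid z\in Z_{\ff'}\}\to V^c$.
\end{proof}

Note that the special equations $\ff$ are not required to define a smooth variety.

\section{A Polynomial Bound in the Kobayashi Conjecture}\label{kobayashi}

Fix non-zero sections $\tau_0,\ldots,\tau_n\in H^0(X,L)$ with no common zero. We take
$$
\delta:=2n-1,\qquad k:=2n(n-1)(n+2),
$$
and consider the equations
$$
F:=\sum_{0\leq i<j\leq n}\ \sum_{l=0}^{\delta}a_{ijl}\,m_{ijl}^{\,r+k},\qquad m_{ijl}:=\tau_i^{\delta-l}\tau_j^{l},\quad a_{ijl}\in H^0(X,L^\epsilon).
$$
Let $\ab$ be the vector space of all $\af=(a_{ijl})$, and put $\theta_{ijl}:=\theta_{m_{ijl}}(a_{ijl})$. By Lemma \ref{division},
\begin{equation}\label{relation}
\sum_{i<j}\sum_l m_{ijl}^{\,r}\,\theta_{ijl}=0\qquad\text{on }Z_F.
\end{equation}
We call the $2n$ sections $\theta_{ij0},\ldots,\theta_{ij\delta}$ the \emph{block} $(i,j)$. The number of sections outside a given block is $2n\big(\binom{n+1}{2}-1\big)=k/2$.

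\begin{lem}\label{generic}
For general $\af$ the following holds. For all $i<j$ and all $z\in Z$ where $\tau_i\tau_j\neq0$, some vector $\theta_{ijl}(z)$ lies outside the subspace of $E'_z$ spanned by the other blocks.
\end{lem}

\begin{proof}
Fix $i<j$, and let $\Sigma\subset Z\times\ab$ be the constructible set of pairs $(z,\af)$ where the assertion fails. Fix $z$ and the coefficients of the other blocks. These blocks span a subspace of $E'_z$ of codimension at least $k/2+1$. By Lemma \ref{division}, requiring $\theta_{ijl}(z)$ to lie in it imposes at least $k/2+1$ independent linear conditions on $a_{ijl}$. There are $2n$ values of $l$, so \eqref{dim} gives
$$
\dim\Sigma\leq\dim Z+\dim\ab-n(k+2)<\dim\ab.
$$
Hence $\Sigma$ does not dominate $\ab$.
\end{proof}

\begin{thm}\label{estimate}
For $\af$ as in Lemma \ref{generic}, every curve $C$ in $Z_F$ with $\deg_CL>0$ satisfies \eqref{curves} with $\beta=n$.
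\end{thm}

\begin{proof}
Choose $i$ with $\tau_i\not\equiv0$ on $C$. At each zero of $\tau_i$, some $\tau_j$ does not vanish. So one of the $n$ functions $u=\tau_j/\tau_i$, $j\neq i$, has at least $\frac1n\deg_CL$ poles, counted with multiplicity:
$$
\deg u\geq\tfrac1n\deg_CL>0.
$$
Since $u$ and $1/u$ have the same degree, we may assume $i<j$.

The rational sections of $E'$ on $C$ form a vector space of dimension $k+1$ over $\cb(C)$. By Lemma \ref{division} it is spanned by regular sections. Let $S$ be the subspace spanned by the blocks other than $(i,j)$. By Lemma \ref{generic}, applied at a general point of $C$, some $\theta_{ijl_0}$ is not in $S$. We can therefore complete $\theta_{ijl_0}$ to a basis by regular sections $v_1,\ldots,v_k$ whose span contains $S$. Set
$$
w_l:=\theta_{ijl}\wedge v_1\wedge\cdots\wedge v_k\in H^0(C,\det E'),
$$
so that $w_{l_0}\neq0$. Take the wedge product of \eqref{relation} with $v_1\wedge\cdots\wedge v_k$. The other blocks disappear, and division by $\tau_i^{\delta r}$ leaves
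$$
w_0+w_1u^r+\cdots+w_\delta u^{\delta r}=0.
$$
Let $w_p$ be the last non-zero coefficient. Then $w_p=-\sum_{l<p}w_l\,u^{-(p-l)r}$. So $w_p$ vanishes to order at least $r\mu$ at each pole of $u$ of order $\mu$. Counting the zeros of $w_p$, we obtain
\[
\deg_CE'\geq r\deg u\geq\tfrac rn\deg_CL.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main}]
Choose $\epsilon\equiv d\pmod\delta$ with $k\leq\epsilon<k+\delta$, and define the integer $r$ by $d=\epsilon+\delta(r+k)$. Then $q<2n(k+1)$. Since $k=\frac94n^3-\frac14n(n-4)^2$ and $n\geq2$, we also have $k+1\leq\frac{19}{8}n^3$. Therefore
$$
q\big(1+n\delta(k+1)\big)<4n^3(k+1)^2<23n^9\leq d.
$$
This is \eqref{large} with $\beta=n$; in particular $r\geq1$, so \eqref{decomp} holds. By Theorems \ref{estimate} and \ref{openness}, $\Lambda$ is ample on $Z_{F'}$ for general $F'\in V$. A general $F'$ defines a smooth hypersurface by Bertini's theorem, and this hypersurface is hyperbolic by Theorem \ref{criterion}.
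\end{proof}

\begin{rem}
Better bounds are known for $(X,L)=(\pb^n,\oc(1))$, with much longer proofs. Building on \cite{DMR10} and on a theorem of Riedl and Yang \cite{RY18}, B\'erczi and Kirwan \cite{BK24} obtained $d\geq16(2n-3)^3(10n-11)$. Cadorel \cite{Cad24} then obtained a bound of order $n^5$ using Green--Griffiths jets. A recent preprint of Guo, Hou and Xie \cite{GHX26} reaches $d\geq2n-2$ for large $n$, for a set of hypersurfaces of full measure rather than a Zariski open set. We know of no earlier polynomial bound for arbitrary $(X,L)$.
\end{rem}

\section{An Effective Bound in the Debarre Conjecture}\label{cotangent}

This section does not use the results of Section \ref{kobayashi}. We follow the choice of equations and the finiteness argument of \cite{BD18}. B\'ezout's inequality over a curve then replaces both Nakamaye's theorem and its effective substitute in \cite{Den16}.

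Take $k:=1$, $\delta:=n$ and $c:=\lceil n/2\rceil$. Let $P(T_X)$ be the bundle of tangent lines of $X$. Now $K_f$ depends only on the tangent line $\ell$ of $f$ at $x=f(0)$, and it determines $\ell$. This gives a bijective morphism $\iota:P(T_X)\to Z$, so $\dim Z=2n-1$. Taking values and derivatives of sections gives exact sequences
$$
0\to\ell^*\otimes L^d_x\to V/K_f\to L^d_x\to0,
$$
whence $\iota^*\Lambda=\oc_{P(T_X)}(1)$.

With $\tau_0,\ldots,\tau_n$ as before, consider the equations
$$
F_p:=\sum_{|I|=n}a_{p,I}\,\tau^{(r+1)I},\qquad a_{p,I}\in H^0(X,L^\epsilon),\quad 1\leq p\leq c.
$$
They define forms of degree $n$ in $y=(y_0,\ldots,y_n)$ with coefficients in $H^0(Z,E')$:
$$
P_p(y):=\sum_{|I|=n}\theta_{\tau^I}(a_{p,I})\,y^I,\qquad\text{so that}\quad [F_p]=P_p(\tau_0^r,\ldots,\tau_n^r).
$$
For $z\in Z$, let $\pb_z\subset\pb^n$ be the subspace defined by $y_j=0$ for all $j$ with $\tau_j(z)=0$. It contains the point $y(z):=[\tau_0^r(z):\cdots:\tau_n^r(z)]$.

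\begin{lem}\label{finite}
For general $\af=(a_{p,I})$ and all $z\in Z_\ff$, the forms $P_1,\ldots,P_c$, evaluated at $z$, have finitely many common zeros in $\pb_z$.
\end{lem}

\begin{proof}
Fix $z$ and a basis of $E'_z$. The components of the $P_p$ restrict to forms $Q_1,\ldots,Q_{2c}$ of degree $n$ on $\pb_z$. By Lemma \ref{division}, the linear map $\af\mapsto(Q_1,\ldots,Q_{2c})$ is onto the space of all such tuples. The point $z$ lies in $Z_\ff$ exactly when all the $Q_j$ vanish at $y(z)$.

Suppose that this holds and that the common zero set is infinite. Since $2c\geq\dim\pb_z$, there is an $i$ such that
$$
\dim\{Q_1=\cdots=Q_i=0\}=\dim\{Q_1=\cdots=Q_{i-1}=0\}\geq1.
$$
So $Q_i$ vanishes on one of the finitely many positive-dimensional components of $\{Q_1=\cdots=Q_{i-1}=0\}$. This imposes at least $n+1$ linear conditions on $Q_i$, because any $n+1$ distinct points impose independent conditions on forms of degree $n$. Each of the other $2c-1$ forms satisfies one condition, namely vanishing at $y(z)$. The constructible set of bad pairs $(z,\af)$ thus has codimension at least $2c+n\geq2n>\dim Z$. Hence it does not dominate the space of coefficients.
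\end{proof}

\begin{thm}\label{bezout}
For $\af$ as in Lemma \ref{finite}, every curve $C$ in $Z_\ff$ with $\deg_CL>0$ satisfies \eqref{curves} with $\beta=n^n$.
\end{thm}

\begin{proof}
At all but finitely many points of $C$, the space $\pb_z$ is one and the same subspace $\pb^s$, and $1\leq s\leq n$. By Lemma \ref{division} there are sections $v_1,v_2$ of $E'$ on $C$ with $v_1\wedge v_2\neq0$. In particular $\deg_CE'\geq0$. So the classes $h:=c_1(\oc_{\pb^s}(1))$ and $D:=nh+c_1(E')$ are nef on $C\times\pb^s$.

The $2c$ expressions $P_p\wedge v_1$ and $P_p\wedge v_2$ are sections of a line bundle of class $D$. They vanish on the graph $\Gamma$ of the map $z\mapsto y(z)$. By Lemma \ref{finite}, their common zero set is finite over a general point of $C$.

Let $Y\subset C\times\pb^s$ be an irreducible subvariety containing $\Gamma$, of dimension $t+1\geq2$. Its fibers over $C$ are infinite, so one of our sections does not vanish identically on $Y$. The zero divisor of this section on $Y$ has a component $Y'\supset\Gamma$, of dimension $t$. By (B),
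$$
h\cdot D^{t-1}\cdot Y'\leq h\cdot D^t\cdot Y.
$$
Descending in this way from $C\times\pb^s$ to $\Gamma$, we find
\[
r\deg_CL=h\cdot\Gamma\leq h\cdot D^s=s\,n^{s-1}\deg_CE'\leq n^n\deg_CE'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{debarre}]
Write $d=\epsilon+n(r+1)$ with $1\leq\epsilon\leq n$. Then $q\leq2n$, and
$$
q(1+2n^{n+1})\leq4n^{n+2}+2n<d.
$$
So \eqref{decomp} holds, and \eqref{large} holds with $\beta=n^n$. By Theorems \ref{bezout} and \ref{openness}, $\Lambda$ is ample on $Z_{\ff'}$ for general $\ff'\in V^c$. A general $\ff'$ defines a smooth complete intersection $Y$, and $\iota$ restricts to a finite morphism $P(T_Y)\to Z_{\ff'}$. Hence $\oc_{P(T_Y)}(1)=\iota^*\Lambda$ is ample, which means that $\Omega_Y$ is ample. Further general hypersurfaces cut out a smooth subvariety $Y'\subset Y$. Its cotangent bundle is a quotient of $\Omega_Y|_{Y'}$, and so it is ample too.
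\end{proof}

\end{document}
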